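\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi{\theenumi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newenvironment{proof}[1][Proof]{\trivlist
  \item[\hskip\labelsep{\itshape #1.}]\upshape}{\nobreak\hfill
  $\square$\endtrivlist}
\newenvironment{other*}[1]{\trivlist
  \item[\hskip\labelsep{\itshape #1.}]\upshape}{\endtrivlist}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\im{im}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\hd{hd}
\DeclareMathOperator\soc{soc}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\rk{rk}
\newcommand\out{\mathrm{out}}
\newcommand\iin{\mathrm{in}}
\newcommand\C{\mathbb C}
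\newcommand\PP{\mathbb P}
\newcommand\cE{\mathcal E}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\fL{\mathfrak L}
\newcommand\bl{\boldsymbol\lambda}
\newcommand\bp{\mathbf p}
\newcommand\bg{\mathbf g}

\begin{document}
\title{Preprojective algebras and minimal components\\of tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a tensor product of any number of irreducible
representations of a simply-laced simple Lie algebra has a smallest
component for the dominance order. This extends the theorem of
Parthasarathy, Ranga Rao and Varadarajan on two factors. The proof
uses families of modules over the
preprojective algebra. It also yields an exact criterion for the
existence of invariants, in terms of bundles on the projective line.
\end{abstract}

\section{Introduction}
\label{se:Intro}
Let $\mathfrak g$ be a complex simple Lie algebra of type $A$, $D$ or
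$E$, and let $V(\lambda)$ be its irreducible representation of highest
weight $\lambda$. Among the highest weights of the components of
$$V(\bl)=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n),$$
there is a largest one for the dominance order, namely
$\lambda_1+\cdots+\lambda_n$. For $n=2$, Parthasarathy, Ranga Rao and
Varadarajan proved in 1967 that there is also a smallest one, the
dominant conjugate of $\lambda_1+w_0\lambda_2$ (see \cite{PRV67} and the
survey \cite{Kumar10}). Their theorem cannot be iterated: for the cube
of the adjoint representation, taking the smallest component twice
returns the adjoint representation and misses the invariant.

In this paper we solve the problem of the existence of a smallest
component for arbitrary $n$. We prove that \emph{$V(\bl)$ always has a
component $V(\delta)$ such that $\delta\leq\nu$ for every component
$V(\nu)$}, and we identify $\delta$ (Theorem~\ref{th:Minimal}). The
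weights $\lambda_j$ are arbitrary. We know of no earlier result of this
kind for three or more factors. There is a classical asymptotic
counterpart: the rescaled highest weights of all the dilations $V(N\bl)$
are dense in a convex polytope \cite{Kirwan84}, which has a unique point
closest to the origin. But this polytope does not tell which components
occur for $N=1$.

We proceed as follows. Let $G$ be the adjoint group of $\mathfrak g$ and
regard the $\lambda_j$ as cocharacters of $G$. Modify the trivial
$G$-bundle on $\PP^1$ at $n$ points, using at the $j$-th point a constant
conjugate of $\lambda_j$. We show that $V(\bl)$ has a non-zero invariant
if and only if one of the bundles so obtained is again trivial
(Theorem~\ref{th:Criterion}). No dilation occurs in this criterion.
The bundles form an irreducible family, and $\delta$ is their generic
splitting type.

The difficult step is to go from an invariant to a trivial bundle. Here
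we work in the setting of Baumann and Kamnitzer \cite{BK12}, who study the
general module in a component of Lusztig's nilpotent variety by means of
two reflection functors $\Sigma_i$ and $\Sigma_i^*$. We consider
the whole family of submodules of an injective module. It carries
a vector bundle that can be described by $\Sigma_i^*$, and an induction
that can be written $M\mapsto\Sigma_i^*\Sigma_iM$ computes Chern numbers of the components.
These numbers turn out to be matrix coefficients in the basic
representation of the loop group, which detect trivial bundles. On the
other hand, a bound on the head of the general module forces one of them
to be positive.

The criterion has two further consequences. One is a transfer of
invariants along homomorphisms of simply-laced groups, a question
discussed by Belkale and Kiers in the appendix of \cite{Kiers19}. The
other concerns the saturation conjecture of Kapovich and Millson
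\cite{KM06}, known for three factors in type $A$ by Knutson and Tao
\cite{KT99} and in type $D$ by the recent preprint \cite{OpenAI26}. We do
not prove this conjecture in type $E$. What we obtain is that
$\delta$ is homogeneous under dilations, up to an error that is
independent of the weights and of their number
(Theorem~\ref{th:Dilation}).

Several ingredients come from elsewhere. The correspondences in
section~\ref{ss:Corr} are Nakajima's \cite{Nakajima98}, written in the
model of \cite{Lusztig98}, and the triangularity argument used there is
Lusztig's \cite{Lusztig00}. That the homology of moduli of quiver
representations is related to lattice vertex operators is known from the
work of Joyce \cite{Joyce21}. In type $A$, invariants were constructed as
determinants by Derksen and Weyman \cite{DW00}, following Schofield, and
by Belkale \cite{Belkale04}. In that type and for $n=3$, our bundles are
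restrictions to a line of the toric bundles used by Klyachko
\cite{Klyachko98}. Finally, section~\ref{ss:Dilation} adapts the argument
of Grauert and M\"ulich \cite{GM75}.

\section{Modules in families}
\label{se:Families}
After fixing the notation, we compute Chern numbers on Grassmannians of
submodules. The only result of this section needed later is
Proposition~\ref{pr:NonZero}.

\subsection{Recall on preprojective algebras}
\label{ss:Preproj}
Let $I$ be the vertex set of the Dynkin diagram. We denote the simple
roots by $\alpha_i$, the fundamental weights by $\omega_i$, the weight and
root lattices by $P$ and $Q$, and we set $Q_+=\sum_i\mathbb N\alpha_i$ and
$\rho=\sum_i\omega_i$. The invariant scalar product is normalized by
$\langle\alpha_i,\alpha_i\rangle=2$. For a weight $\lambda$, we write
$\lambda(i)=\langle\lambda,\alpha_i\rangle$ and $\lambda^*=-w_0\lambda$,
and we denote its dominant conjugate by $\overline\lambda$. The relation
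$\mu\leq\lambda$ means $\lambda-\mu\in Q_+$.

Let $\Pi$ be the preprojective algebra of the diagram over $\C$. It is
finite dimensional, and so are all the modules we consider. A module $M$
consists of vector spaces $M_i$ and of linear maps in both directions
along each edge; its dimension-vector is $\sum_i(\dim M_i)\alpha_i$.
Let $\widetilde M_i$ be the direct sum of the spaces $M_j$ for $j$
adjacent to $i$. With suitable signs, the maps incident to $i$ assemble
into a diagram
$$\widetilde M_i\xrightarrow{\ \iin\ }M_i\xrightarrow{\ \out\ }
\widetilde M_i,$$
and the relation at $i$ is $\iin\circ\out=0$. Let $S_i$ be the simple
module at $i$. The $S_i$-isotypic parts of the socle and of the head of
$M$ are $\soc_iM=\ker(\out)$ and $\hd_iM=\coker(\iin)$.

The reflection functors $\Sigma_i$ and $\Sigma_i^*$ of \cite{BK12},
section~2.2, replace $M_i$ by $\ker(\iin)$ and by $\coker(\out)$,
respectively. There is a canonical morphism $\Sigma_i^*M\to M$, induced by
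$\iin$. The composite $\Sigma_i^*\Sigma_iM$ is the submodule of $M$ in
which $M_i$ is replaced by $\im(\iin)$.

Let $\Lambda(\beta)$ be the variety of module structures on a fixed graded
vector space of dimension-vector $\beta$, and let $G(\beta)$ be the
automorphism group of this graded space. We need two known facts.
\begin{description}
\item[(P1)] The variety $\Lambda(\beta)$ has pure dimension
$\dim G(\beta)-\langle\beta,\beta\rangle/2$.
\item[(P2)] If $V(\lambda+\nu-\beta)$ occurs in $V(\lambda)\otimes V(\nu)$,
then there is a module $M$ of dimension-vector $\beta$ such that
$\dim\soc_iM\leq\lambda(i)$ and $\dim\hd_iM\leq\nu(i)$ for all $i\in I$.
\end{description}
The first is Theorem~8.7 in \cite{Lusztig90}. The second combines the
tensor product rule for crystals \cite{Kashiwara95} with Theorem~5.3.2 in
\cite{KS97}. Indeed, in the notation of \cite{BK12}, section~5.1, the
multiplicity counts the elements $b\in B(-\infty)$ of weight $\beta$ with
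$\varphi_i(b^*)\leq\lambda(i)$ and $\varphi_i(b)\leq\nu(i)$, and these two
numbers are the general values of $\dim\soc_i$ and $\dim\hd_i$ on the
component of $\Lambda(\beta)$ indexed by $b$.

\subsection{Grassmannians of submodules}
\label{ss:Grass}
We fix a dominant weight $\lambda$ until the end of
section~\ref{se:Families}. Let $J$ be the injective module with socle
$\bigoplus_iS_i^{\lambda(i)}$; it is the dual of the module $N(\lambda)$ of
\cite{BK12}. Let $\fL(\beta)$ be the projective variety of submodules
$M\subseteq J$ of dimension-vector $\beta$. The spaces $M_i$ form vector
bundles $\cM_i$ on $\fL(\beta)$.

Set $W_i=\soc_iJ$ and choose a linear retraction $r_i:J_i\to W_i$. For
each $M\subseteq J$, the map $(\out,r_i):M_i\to\widetilde M_i\oplus W_i$
is injective. Therefore
$$\mathcal C_i=\coker\bigl(\cM_i\to\widetilde\cM_i\oplus W_i\bigr)$$
is a vector bundle on $\fL(\beta)$, and $(\iin,0)$ induces a morphism
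$\phi_i:\mathcal C_i\to\cM_i$. In the language of \cite{BK12},
section~3.2, the maps $r_i$ turn $M$ into a stable framed module
$\widehat M$, and $\phi_i$ is the component at $i$ of the canonical
morphism $\Sigma_i^*\widehat M\to\widehat M$.

\begin{lemma}
\label{le:Grass}
\begin{enumerate}
\item\label{it:Ga} The variety $\fL(\beta)$ is empty or has pure dimension
$d(\beta)=\langle\lambda,\beta\rangle-\langle\beta,\beta\rangle/2$.
\item\label{it:Gb} At a point $M\in\fL(\beta)$, the cokernel of $\phi_i$
is $\hd_iM$, and $(\out,r_i)$ identifies $\soc_i(J/M)$ with the kernel of
$\phi_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $J$ is injective, $\Hom_\Pi(M,J)$ has dimension
$\langle\lambda,\beta\rangle$ for every $M\in\Lambda(\beta)$. These spaces
thus form a vector bundle on $\Lambda(\beta)$. The injective morphisms
form an open subset of its total space, and this open subset is a
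principal $G(\beta)$-bundle over $\fL(\beta)$. So \ref{it:Ga} follows
from~(P1).

The statement about the cokernel is clear. We claim that the complex
$$0\to J_i\xrightarrow{(\out,r_i)}\widetilde J_i\oplus W_i
\xrightarrow{(\iin,0)}J_i$$
is exact. Given $y\in\widetilde J_i$ with $\iin(y)=0$, we obtain an
extension of $S_i$ by $J$ by adjoining to $J_i$ a vector $v$ with
$\out(v)=y$. This extension splits, so $y\in\out(J_i)$. Moreover
$(\out,r_i)$ maps $\soc_iJ$ onto $0\oplus W_i$. This proves the claim.
It follows that $(\out,r_i)$ maps
$\{v\in J_i\mid\out(v)\in\widetilde M_i\}$ isomorphically onto the kernel
of $\widetilde M_i\oplus W_i\to M_i$. Dividing by $M_i$ gives~\ref{it:Gb}.
\end{proof}

\subsection{Correspondences}
\label{ss:Corr}
We denote Chow groups with rational coefficients by $A_*$. Let $i\in I$
and $c\geq1$. Let $\pi:\Gr(c,\mathcal C_i)\to\fL(\beta)$ be the Grassmann
bundle, with tautological subbundle $\mathcal S$. The map $\phi_i$ defines
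a section of $\Hom(\mathcal S,\pi^*\cM_i)$. By
Lemma~\ref{le:Grass}~\ref{it:Gb}, its zero locus is
$$Y=\{M\subseteq M'\subseteq J\mid M\in\fL(\beta),\ M'/M\cong S_i^c\}.$$
Let $q:Y\to\fL(\beta+c\alpha_i)$ be the map that retains $M'$. We define
$$E_i^{(c)}:A_{d(\beta)}(\fL(\beta))\to
A_{d(\beta+c\alpha_i)}(\fL(\beta+c\alpha_i))$$
by pulling back along $\pi$, applying the localized top Chern class of our
section (\cite{Fulton98}, section~14.1), and pushing forward along $q$.
The dimensions agree, because
$$c(\rk\mathcal C_i-c)-c\rk\cM_i=c\langle\lambda-\beta,\alpha_i\rangle-c^2
=d(\beta+c\alpha_i)-d(\beta).$$

The variety $\fL(0)$ is a point. We call \emph{monomial} a non-zero class
of the form
\begin{equation}
\zeta=E_{i_m}^{(c_m)}\cdots E_{i_1}^{(c_1)}[\fL(0)].
\label{eq:Monomial}
\end{equation}

\begin{proposition}
\label{pr:Span}
The class of each irreducible component of $\fL(\beta)$ is a linear
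combination of monomials.
\end{proposition}
\begin{proof}
We argue by induction on the height of $\beta$, and may assume
$\beta\neq0$. For a component $Z$, let $\varphi_i(Z)$ be the general value
of $\dim\hd_i$ on $Z$. A non-zero module has a non-zero head, so
$\varphi_i(Z)>0$ for some $i$. We fix $i$ and treat all the components
with $c=\varphi_i(Z)>0$, by descending induction on $c$.

Consider the correspondence $Y$ between $\fL(\beta-c\alpha_i)$ and
$\fL(\beta)$. If $(M,M')\in Y$, then $M$ and $M'$ have the same image of
$\iin$ at $i$, so
\begin{equation}
\dim\hd_iM'=c+\dim\hd_iM.
\label{eq:Heads}
\end{equation}
Let $\Omega\subseteq\fL(\beta-c\alpha_i)$ be the open set where
$\hd_iM=0$. Over $\Omega$, the map $\phi_i$ is surjective, so the section
that defines $Y$ is transverse to zero on each fiber of $\pi$, and $Y$ is
the Grassmann bundle $\Gr(c,\ker\phi_i)$. The map $q$ sends this bundle
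bijectively onto the locus where $\dim\hd_iM'=c$, the inverse being given
by $M=\Sigma_i^*\Sigma_iM'$. This locus contains a dense subset of $Z$.
Hence there is a component $Z'$ of $\fL(\beta-c\alpha_i)$ such that $Z$ is
the closure of $q(Y')$, where $Y'$ is the part of $Y$ above
$Z'\cap\Omega$.

The localized top Chern class maps $\pi^*[Z']$ to the sum of
$[\overline{Y'}]$ and of a cycle that lies above the complement of
$\Omega$. By (\ref{eq:Heads}) and Lemma~\ref{le:Grass}~\ref{it:Ga}, the
difference $E_i^{(c)}[Z']-[Z]$ is therefore a linear combination of
components $Z''$ with $\varphi_i(Z'')>c$. Both inductive hypotheses now
apply.
\end{proof}

\subsection{Chern numbers}
\label{ss:Chern}
Let $\mathbf k=(k_1,\ldots,k_l)$ be a word in the alphabet $I$. Its weight
is $\beta=\alpha_{k_1}+\cdots+\alpha_{k_l}$. We say that the variable
$x_a$ has color $k_a$, and we set
$$\Delta_{\mathbf k}=\prod_{a<b}(x_b-x_a)^{\langle\alpha_{k_a},
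\alpha_{k_b}\rangle},$$
expanded in the region $|x_1|<\cdots<|x_l|$. For a power series $f$ in
$x_1,\ldots,x_l$, we put
$$R_{\mathbf k}(f)=\Res\Bigl(f\,\Delta_{\mathbf k}\prod_a
x_a^{-\lambda(k_a)}\Bigr),$$
where $\Res$ takes the coefficient of $x_a^{-1}$ for each variable $x_a$.
By homogeneity, only the part of $f$ of degree $d(\beta)$ contributes.

If $f$ is symmetric in the variables of each color, then we may substitute
the Chern roots of $\cM_i$ for the variables of color $i$. We denote the
resulting class on $\fL(\beta)$ by $f(\cM)$.

\begin{lemma}
\label{le:Residue}
Let $\zeta$ be the monomial (\ref{eq:Monomial}) and let $\mathbf k$ be the
word made of $c_1$ letters $i_1$, followed by $c_2$ letters $i_2$, and so
on. Then, with a sign independent of $f$,
$$\int_\zeta f(\cM)=\pm\frac{R_{\mathbf k}(f)}{c_1!\cdots c_m!}.$$
\end{lemma}
\begin{proof}
We may assume that $f$ is a polynomial. Consider one operator
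$E_i^{(c)}$, and let $y_1,\ldots,y_s$ be the Chern roots of
$\mathcal C_i$. For a symmetric polynomial $F$ in the Chern roots
$x_1,\ldots,x_c$ of $\mathcal S$, the push-forward formula for Grassmann
bundles reads
$$\pi_*F=\sum_{|A|=c}\frac{F(y_A)}{\prod_{a\in A,\,b\notin A}(y_b-y_a)}
=\pm\frac1{c!}\Res\frac{F(x)\prod_{a<b}(x_b-x_a)^2}
{\prod_{a,b}(x_a-y_b)}.$$
Here the last fraction is expanded at $x_a=\infty$, and the second
equality is the residue theorem. The top Chern class of
$\Hom(\mathcal S,\pi^*\cM_i)$ is $\pm\prod_a\chi_i(x_a)$, where
$\chi_j(x)=\prod(x-v)$, the product being taken over the Chern roots $v$
of $\cM_j$. The definition of $\mathcal C_i$ gives
$$\frac{\chi_i(x)}{\prod_b(x-y_b)}=x^{-\lambda(i)}\prod_{j\in I}
\chi_j(x)^{\langle\alpha_i,\alpha_j\rangle}.$$
Lastly, $q^*\cM_j=\pi^*\cM_j$ for $j\neq i$, and $q^*\cM_i$ is an
extension of $\mathcal S$ by $\pi^*\cM_i$. The projection formula thus
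shows that the integral of $f(\cM)$ over $E_i^{(c)}\zeta'$ is the integral
over $\zeta'$ of
$$\pm\frac1{c!}\Res\Bigl(f(\cM,x_1,\ldots,x_c)\prod_{a<b}(x_b-x_a)^2
\prod_a\Bigl(x_a^{-\lambda(i)}\prod_{j\in I}
\chi_j(x_a)^{\langle\alpha_i,\alpha_j\rangle}\Bigr)\Bigr).$$
This is again a polynomial in the Chern roots of the bundles $\cM_j$,
symmetric in each color. The factors that multiply $f$ are exactly the
factors of $\Delta_{\mathbf k}\prod_ax_a^{-\lambda(k_a)}$ that involve one
of the last $c$ variables. The lemma follows by induction on $m$.
\end{proof}

\begin{proposition}
\label{pr:NonZero}
If $V(\lambda+\nu-\beta)$ occurs in $V(\lambda)\otimes V(\nu)$, then there
is a word $\mathbf k$ of weight $\beta$ such that
$$R_{\mathbf k}\Bigl(\prod_a(1+x_a)^{-\nu(k_a)}\Bigr)\neq0.$$
\end{proposition}
\begin{proof}
For $\beta=0$, we take the empty word. Suppose $\beta\neq0$. The module
$M$ given by (P2) embeds in $J$, thanks to the bound on its socle. Let $Z$
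be a component of $\fL(\beta)$ that contains it. Over $Z$, the bundle
$\mathcal F=\bigoplus_i\cM_i^{\nu(i)}$ is a subbundle of the trivial
bundle with fiber $F=\bigoplus_iJ_i^{\nu(i)}$.

A point of the total space of $\mathcal F$ is a submodule of $J$ together
with a family of its elements. The points for which the family generates
the submodule form an open set, which is not empty, thanks to the bound on
the head of $M$. On this open set the projection $\mathcal F\to F$ is
injective, since a submodule is determined by a family of generators. The
morphism $\PP(\mathcal F)\to\PP(F)$ between the spaces of lines is
therefore generically finite onto its image. By the definition of Segre
classes (\cite{Fulton98}, sections~3.1 and~3.2),
$$\int_Zc(\mathcal F)^{-1}=\int_{\PP(\mathcal F)}
c_1(\cO(1))^{\dim\PP(\mathcal F)}>0.$$
By Proposition~\ref{pr:Span}, the class $\prod_ic(\cM_i)^{-\nu(i)}$ then
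has a non-zero integral over some monomial. We conclude with
Lemma~\ref{le:Residue}.
\end{proof}

\section{The bundles $\cE(\bl,\bp,\bg)$}
\label{se:Bundles}
Let $G$ be the adjoint group of $\mathfrak g$ and $\widetilde G$ its simply
connected cover. We fix opposite Borel subgroups $B=TU$ and $B^-$ of $G$.
The scalar product identifies $P$ with the lattice of cocharacters of $T$.
We write $t\mapsto t^\lambda$ for the cocharacter $\lambda$, so that
$t^\lambda$ acts on $\mathfrak g_\alpha$ by
$t^{\langle\lambda,\alpha\rangle}$. Note that $t^\lambda$ and
$t^{-\lambda^*}$ are conjugate. We denote the local ring of $\PP^1$ at a
point $p$ by $\cO_p$.

Let $\bl=(\lambda_1,\ldots,\lambda_n)$ be dominant weights,
$\bp=(p_1,\ldots,p_n)$ distinct points of $\PP^1$, and
$\bg=(g_1,\ldots,g_n)$ elements of $G$. We define a principal $G$-bundle
$\cE(\bl,\bp,\bg)$ on $\PP^1$ as follows. Its local sections are the
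rational maps $h$ from $\PP^1$ to $G$ that are regular away from the
points $p_j$ and that satisfy
$$h\in g_j\,t_j^{-\lambda_j}\,G(\cO_{p_j})$$
at $p_j$, where $t_j$ is a local coordinate at $p_j$. This condition does
not depend on the choice of $t_j$, and it depends on $g_j$ only through the
coset $g_jB$.

\begin{theorem}
\label{th:Criterion}
The following conditions are equivalent.
\begin{enumerate}
\item\label{it:Ca} The tensor product $V(\bl)$ contains a non-zero
invariant vector.
\item\label{it:Cb} The bundle $\cE(\bl,\bp,\bg)$ is trivial for some
$(\bp,\bg)$.
\end{enumerate}
\end{theorem}

The proof occupies sections~\ref{ss:Theta} to~\ref{ss:Gluing}.

\subsection{Recall on bundles on the projective line}
\label{ss:RecallBun}
For $\phi\in G(\C(t))$, let $\cE[\phi]$ be the bundle that has the section
$1$ over $\PP^1\setminus\{0\}$ and the section $\phi$ near $0$. By
\cite{Grothendieck57}, each $G$-bundle $\cE$ on $\PP^1$ is isomorphic to
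$\cE[t^{-\delta}]$ for a unique dominant weight $\delta$, called its type.
The vector bundle associated with $\cE$ and with a representation of $G$
is the sum of the line bundles $\cO(\langle\delta,\eta\rangle)$, where
$\eta$ runs over the weights of the representation. In particular:
\begin{description}
\item[(B)] If $\chi\in Q$ is dominant, then $\langle\delta,\chi\rangle$
is the largest degree of a line subbundle of $\cE\times^GV(\chi)$.
\end{description}

\begin{lemma}
\label{le:Generic}
In a family of $G$-bundles on $\PP^1$ parametrized by a variety, the locus
where the type is $\leq\nu$ is open, for each $\nu$. If the variety is
irreducible, then there is a smallest type, and it is attained on a dense
open set.
\end{lemma}
\begin{proof}
The class of the type in $P/Q=\pi_1(G)$ is a topological invariant, hence
is locally constant. By (B), the coordinates of the type on the simple
roots are upper semicontinuous. This gives the first assertion. Let now
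$\delta$ be minimal among the types that occur. The locus where the type
is $\delta$ is then open. If $\nu$ occurs, this locus meets the open set
where the type is $\leq\nu$, whence $\delta\leq\nu$.
\end{proof}

\subsection{From a trivial bundle to an invariant}
\label{ss:Theta}
For any $G$-bundle $\cE$, the vector bundle $\ad\cE\otimes\cO(-1)$ has
Euler characteristic zero, and its cohomology vanishes exactly when $\cE$
is trivial. On the base of a family, the line bundle
$$\mathcal D=\det R\Gamma(\PP^1,\ad\cE\otimes\cO(-1))^{-1}$$
thus has a canonical section $\vartheta$, which vanishes exactly at the
non-trivial bundles. Let $\mathsf h$ be the Coxeter number. We use the
following known fact \cite{KNR94,LS97,Sorger99}: on the stack of
$\widetilde G$-bundles on $\PP^1$, the line bundle $\mathcal D$ is the
$2\mathsf h$-th power of a line bundle that has a non-zero section
$\sigma$. This stack is smooth and the trivial bundle is a dense open point
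in it, so any two sections of $\mathcal D$ are proportional. Hence
$\vartheta$ is a scalar multiple of $\sigma^{2\mathsf h}$.

\begin{proof}[Proof that \ref{it:Cb} implies \ref{it:Ca}]
Fix $\bp$ as in \ref{it:Cb} and consider the family $\cE(\bl,\bp,\bg)$
over $X=(G/B)^n$. The section $\vartheta$ is not identically zero on $X$.
All the bundles in the family are topologically trivial, so the family
lifts to $\widetilde G$ locally on $X$ for the \'etale topology. The
divisor of $\vartheta$ is thus of the form $2\mathsf hD$, with $D$ an
effective divisor on $X$, possibly zero. The support of $D$ is stable
under the diagonal action of $G$. Since $G$ is connected, $D$ is stable.

Near $p_j$, the sheaf $\ad\cE(\bl,\bp,\bg)$ is the translate by $g_j$ of
the lattice
$$(\operatorname{Lie}T\otimes\cO_{p_j})\oplus\bigoplus_\alpha
\bigl(\mathfrak g_\alpha\otimes t_j^{-\langle\lambda_j,\alpha\rangle}
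\cO_{p_j}\bigr).$$
On the determinant of this lattice relative to
$\mathfrak g\otimes\cO_{p_j}$, the group $B$ acts by the character
$\sum_\alpha\langle\lambda_j,\alpha\rangle\alpha=2\mathsf h\lambda_j$,
the sum being over all the roots. Therefore
$\mathcal D\cong\mathcal L^{2\mathsf h}$, where $\mathcal L$ is the
homogeneous line bundle on $X$ whose fiber at the base point has weight
$(-\lambda_1,\ldots,-\lambda_n)$. The Picard group of $X$ is torsion free,
so $\cO(D)\cong\mathcal L$. By the Borel-Weil theorem, an equation of $D$
spans a $\widetilde G$-stable line in $H^0(X,\mathcal L)=V(\bl)^*$. Such a
line consists of invariants.
\end{proof}

\subsection{Three factors}
\label{ss:Three}
Let $\mathbb V$ be the basic representation of the affine algebra of
$\mathfrak g$. As $\mathfrak g$ is simply-laced, the construction of
Frenkel and Kac \cite{FK80} realizes $\mathbb V$ as the tensor product of a
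Fock space with the group algebra of $Q$. For $\beta\in Q$, let
$|\beta\rangle$ be the vector $1\otimes e^\beta$. It spans a weight space
of the affine algebra; let $\langle\beta|$ be the corresponding coordinate.
Let $e_i\in\mathfrak g_{\alpha_i}$ be the Chevalley generators and set
$e_i(x)=\sum_m(e_i\otimes t^m)x^{-m-1}$. The product formula for vertex
operators gives, for each word $\mathbf k$ of weight $\beta$,
\begin{equation}
\langle\beta|\,e_{k_l}(x_l)\cdots e_{k_1}(x_1)\,|0\rangle=
\pm\Delta_{\mathbf k}.
\label{eq:Vertex}
\end{equation}

The group $\widetilde G(\C((t)))$ acts projectively on $\mathbb V$ (see
\cite{LS97}). For $f\in\C((t))$, the operator $e_i\otimes f$ is locally
nilpotent, and its exponential gives the action of $\exp(fe_i)$. For
$\beta\in Q$, the element $t^\beta$ permutes the weight spaces and maps the
line of $|\beta\rangle$ to that of $|0\rangle$. The subgroups
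$\widetilde G(\C[[t]])$ and $\widetilde G(\C[t^{-1}])$ fix the lines of
$|0\rangle$ and of $\langle0|$, respectively. The Birkhoff decomposition
then shows that
\begin{equation}
\langle\beta|\,\phi\,|0\rangle\neq0\ \Longrightarrow\
t^\beta\phi\in\widetilde G(\C[t^{-1}])\;\widetilde G(\C[[t]]).
\label{eq:BigCell}
\end{equation}

\begin{proof}[Proof that \ref{it:Ca} implies \ref{it:Cb} for $n\leq3$]
Adding zero weights if necessary, we may assume $n=3$. Write
$\bl=(\lambda^*,\nu^*,\mu)$. Then $V(\mu)$ occurs in
$V(\lambda)\otimes V(\nu)$. Set $\beta=\lambda+\nu-\mu$ and take a word
$\mathbf k$ as in Proposition~\ref{pr:NonZero}.

Put $\gamma=t^{-\lambda}(1+t)^{-\nu}$, an element of $T(\C(t))$.
Conjugation by $\gamma$ maps $e_i$ to $e_i\otimes f_i$, where
$f_i=t^{-\lambda(i)}(1+t)^{-\nu(i)}$. By (\ref{eq:Vertex}),
$$\langle\beta|\,(e_{k_l}\otimes f_{k_l})\cdots(e_{k_1}\otimes f_{k_1})\,
|0\rangle=\pm R_{\mathbf k}\Bigl(\prod_a(1+x_a)^{-\nu(k_a)}\Bigr)\neq0.$$
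This number is the coefficient of $s_1\cdots s_l$ in the polynomial
$$\langle\beta|\,\exp(s_l\,e_{k_l}\otimes f_{k_l})\cdots
\exp(s_1\,e_{k_1}\otimes f_{k_1})\,|0\rangle.$$
We can thus find $u=\exp(s_le_{k_l})\cdots\exp(s_1e_{k_1})$ in $U$ such
that $\langle\beta|\,\gamma u\gamma^{-1}\,|0\rangle\neq0$. Applying
(\ref{eq:BigCell}) and projecting to $G$, we get
$$t^\beta\gamma u\gamma^{-1}=\phi_-\phi_+,\qquad
\phi_-\in G(\C[t^{-1}]),\quad\phi_+\in G(\C[[t]]).$$
This equation shows that $\phi_+$ is rational, so $\phi_+\in G(\cO_0)$.
Now consider
$$h=t^{\lambda-\beta}(1+t)^\nu\phi_-=u\,t^\lambda(1+t)^\nu\phi_+^{-1}.$$
By the second expression, $h\in u\,t^\lambda G(\cO_0)$. By the first one,
$h$ is regular away from $0$, $-1$ and $\infty$, it belongs to
$(1+t)^\nu G(\cO_{-1})$, and it belongs to $(1/t)^{-\mu}G(\cO_\infty)$.
Hence $h$ is a global section of $\cE(\bl,\bp,\bg)$ for
$\bp=(0,-1,\infty)$ and a suitable $\bg$.
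\end{proof}

\subsection{Gluing}
\label{ss:Gluing}
\begin{proof}[End of the proof of Theorem~\ref{th:Criterion}]
We prove that \ref{it:Ca} implies \ref{it:Cb} by induction on $n\geq4$.
There is a dominant weight $\kappa$ such that both
$(\lambda_1,\lambda_2,\kappa^*)$ and $(\kappa,\lambda_3,\ldots,\lambda_n)$
satisfy \ref{it:Ca}. Each of these two tuples thus gives a trivial bundle;
let $h_1$ and $h_2$ be global sections.

We may compose each $h_m$ with an automorphism of $\PP^1$ and multiply it
on both sides by elements of $G$. So we may assume that $\kappa^*$ is
placed at $\infty$, that $\kappa$ is placed at $0$, and that
$$h_1=t^{-\kappa}v_1,\quad h_2=t^{-\kappa}v_2,\qquad
v_1\in G(\cO_\infty),\quad v_1(\infty)=1,\quad v_2\in G(\cO_0).$$
We may also assume that $p_3,\ldots,p_n$ lie outside the closed unit disc.
For $\epsilon\neq0$, put
$$h_\epsilon(t)=\epsilon^{-\kappa}h_1(t/\epsilon)=
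t^{-\kappa}v_1(t/\epsilon),$$
and let $\cE_\epsilon$ be the bundle defined by $\bl$, by the points
$(\epsilon p_1,\epsilon p_2,p_3,\ldots,p_n)$ and by the elements
$(\epsilon^{-\kappa}g_1,\epsilon^{-\kappa}g_2,g_3,\ldots,g_n)$.

For small $\epsilon$, the map $h_\epsilon$ is a section of $\cE_\epsilon$
over $\{|t|\leq1\}$, and $h_2$ is a section over $\{|t|\geq1\}$. The
transition function is $v_2(t)^{-1}v_1(t/\epsilon)$. Near the unit circle,
it extends holomorphically to $\epsilon=0$, where it becomes $v_2^{-1}$.
Since $v_2$ is regular on the closed unit disc, the limit bundle is
trivial. The trivial bundle is rigid, for $H^1(\PP^1,\cO)=0$. Hence
$\cE_\epsilon$ is trivial for small $\epsilon\neq0$, analytically and
therefore algebraically.
\end{proof}

\section{The minimal component}
\label{se:Minimal}
The pairs $(\bp,\bg)$ form an irreducible variety. By
Lemma~\ref{le:Generic}, the bundles $\cE(\bl,\bp,\bg)$ have a smallest
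type, which is also their generic type. We denote it by $\delta(\bl)$.

\begin{theorem}
\label{th:Minimal}
The representation $V(\delta(\bl))$ occurs in $V(\bl)$, and
$\delta(\bl)\leq\nu$ for every $V(\nu)$ that occurs in $V(\bl)$.
\end{theorem}

We first prove this theorem, and then turn to dilations and to
homomorphisms.

\subsection{Adding and removing a point}
\label{ss:AddRemove}
\begin{lemma}
\label{le:OnePoint}
Let $\nu$ be a dominant weight and let $v\in G(\cO_0)$.
\begin{enumerate}
\item\label{it:OPa} The type of $\cE[v\,t^{-\nu}]$ is $\leq\nu$.
\item\label{it:OPb} If $v(0)=1$, then $\cE[t^{-\nu}v\,t^\nu]$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the family $\cE[v(st)\,t^{-\nu}]$, where $s\in\C$. For $s\neq0$,
this bundle is the pull-back of $\cE[v\,t^{-\nu}]$ by $t\mapsto st$, so it
has the same type. For $s=0$, it has type $\nu$. Lemma~\ref{le:Generic}
then gives~\ref{it:OPa}.

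If $v(0)=1$, we can write $v=v_+v_-$ with $v_+\in U(\cO_0)$ and
$v_-\in B^-(\cO_0)$. As $\nu$ is dominant, $t^{-\nu}v_-t^\nu$ is regular at
$0$. The bundle in \ref{it:OPb} is thus $\cE[t^{-\nu}v_+t^\nu]$, which is
induced from a $U$-bundle. Each $U$-bundle on $\PP^1$ is trivial, because
$U$ is unipotent and $H^1(\PP^1,\cO)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Minimal}]
Set $\delta=\delta(\bl)$. Choose a bundle $\cE=\cE(\bl,\bp,\bg)$ of type
$\delta$, with no point $p_j$ at $0$, and an isomorphism
$\cE\cong\cE[t^{-\delta}]$. Near $0$, the constant maps are sections of
$\cE$. We can choose $g\in G$ so that the constant section $g$ corresponds
to $t^{-\delta}v$, with $v\in G(\cO_0)$ and $v(0)=1$. Let $\cE'$ be the
bundle that agrees with $\cE$ away from $0$ and has the section
$g\,t^\delta$ near $0$. It is one of the bundles attached to the tuple
$(\bl,\delta^*)$. It is also isomorphic to $\cE[t^{-\delta}v\,t^\delta]$,
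hence is trivial by Lemma~\ref{le:OnePoint}~\ref{it:OPb}. By
Theorem~\ref{th:Criterion}, $V(\bl)\otimes V(\delta)^*$ has a non-zero
invariant. Thus $V(\delta)$ occurs in $V(\bl)$.

Suppose now that $V(\nu)$ occurs in $V(\bl)$. By
Theorem~\ref{th:Criterion}, one of the bundles attached to $(\bl,\nu^*)$
has a global section $h$. We may assume that the last point is $0$, so that
$g\,t^\nu=hv$ with $g\in G$ and $v\in G(\cO_0)$. Forgetting this point, we
obtain a bundle $\cE(\bl,\bp,\bg)$. It has the section $h$ away from $0$
and the section $g=hv\,t^{-\nu}$ near $0$, so it is isomorphic to
$\cE[v\,t^{-\nu}]$. By Lemma~\ref{le:OnePoint}~\ref{it:OPa}, its type is
$\leq\nu$. Therefore $\delta\leq\nu$.
\end{proof}

\begin{other*}{Example}
Let $n=2$. Two general Borel subgroups are opposite, so the general bundle
is induced from a $T$-bundle of degree $\lambda_1+w_0\lambda_2$. We recover
the formula $\delta(\lambda_1,\lambda_2)=\overline{\lambda_1+w_0\lambda_2}$
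of \cite{PRV67}.
\end{other*}

The case of three factors has a consequence for ordinary products of two
representations. In the statement below, taking $\nu=0$ gives back the
minimal component.

\begin{corollary}
\label{co:Nearest}
Let $\nu$ be any dominant weight. When $V(\kappa)$ runs over the components
of $V(\bl)$, the weights $\overline{\kappa-\nu}$ have a smallest element,
namely $\delta(\bl,\nu^*)$.
\end{corollary}
\begin{proof}
The weight $\overline{\kappa-\nu}$ is the smallest highest weight in
$V(\kappa)\otimes V(\nu^*)$. It remains to apply Theorem~\ref{th:Minimal}
to $V(\bl)\otimes V(\nu^*)$.
\end{proof}

\subsection{Dilations}
\label{ss:Dilation}
\begin{theorem}
\label{th:Dilation}
Let $N\geq1$ and write
$\delta(\bl)-\frac1N\delta(N\bl)=\sum_ic_i\alpha_i$. Then
$0\leq c_i\leq\langle\rho,\omega_i\rangle$ for all $i\in I$, and $c_i=0$
whenever $\langle\delta(\bl),\alpha_i\rangle\geq2$.
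\end{theorem}
\begin{proof}
Set $\delta=\delta(\bl)$ and $\delta'=\delta(N\bl)$. Viewing an invariant
for $(\bl,\delta^*)$ as a section of a line bundle on $(G/B)^{n+1}$ and
raising it to the $N$-th power, we see that $V(N\delta)$ occurs in
$V(N\bl)$. So $\delta'\leq N\delta$, which means that all the $c_i$ are
non-negative.

Suppose that $\delta(i)\geq2$. We fix $\bg$ so that the set $\Omega$ of all
$\bp\in\C^n$ for which $\cE(\bl,\bp,\bg)$ has type $\delta$ and
$\cE(N\bl,\bp,\bg)$ has type $\delta'$ is not empty. This set is open, and
it is stable under simultaneous translation of the points $p_j$.

Let $P_i\supseteq B$ be the maximal parabolic subgroup attached to $i$.
Since $\delta(i)>0$, the Harder-Narasimhan filtration of the adjoint bundle
gives each bundle of type $\delta$ a canonical reduction to $P_i$. The type
being constant on $\Omega$, this reduction depends algebraically on $\bp$.
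It is described by a map $f(\bp,t)$ with values in $G/P_i$, regular for
$t\notin\{p_1,\ldots,p_n\}$, and such that
$$f=g_j\,(t-p_j)^{-\lambda_j}f_j$$
with $f_j$ regular near the divisor $t=p_j$. For fixed $\bp$, the pull-back
of the vertical tangent bundle of $\cE(\bl,\bp,\bg)/P_i$ by the reduction
is
$$\mathcal N\cong\bigoplus_{\langle\alpha,\omega_i\rangle<0}
\cO(\langle\delta,\alpha\rangle),$$
where $\alpha$ runs over roots. Differentiating the local expressions of
$f$, we see that $\partial f/\partial p_j$ is a section of $\mathcal N$
with at most a simple pole at $p_j$ and no other pole. All the summands of
$\mathcal N$ have degree $\leq-2$, so this section vanishes. Thus $f$ does
not depend on $\bp$. Being canonical, $f$ is invariant under simultaneous
translation of $\bp$ and $t$. Hence $f$ is constant.

Choose a positive multiple $\chi$ of $\omega_i$ that belongs to $Q$. The
point $f\in G/P_i$ is a line $\C w$ in $V(\chi)$. In
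$\cE(\bl,\bp,\bg)\times^GV(\chi)$, the constant vector $w$ spans the line
subbundle defined by the reduction, which has degree
$\langle\delta,\chi\rangle$. By the definition of our bundles, this degree
is also $\sum_jm_j$, where $m_j$ is the minimum of
$\langle\lambda_j,\eta\rangle$ over the weights $\eta$ that occur in
$g_j^{-1}w$. In $\cE(N\bl,\bp,\bg)\times^GV(\chi)$, the same vector
therefore spans a line subbundle of degree $N\langle\delta,\chi\rangle$.
Property~(B) gives
$N\langle\delta,\chi\rangle\leq\langle\delta',\chi\rangle$, whence $c_i=0$.

Finally, let $\xi=\sum_ic_i\alpha_i$. If $\delta(i)\leq1$, then
$\xi(i)\leq1$, because $\delta'$ is dominant. Otherwise $c_i=0$, and then
$\xi(i)\leq0$. So $\rho-\xi$ is dominant, and its coordinates on the simple
roots are non-negative.
\end{proof}

\begin{other*}{Remark}
Suppose that $\sum_j\lambda_j\in Q$ and that $V(N\bl)$ has a non-zero
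invariant for some $N$. Saturation would assert that $\delta(\bl)=0$.
Theorem~\ref{th:Dilation} gives the weaker conclusion that $\delta(\bl)$
is a sum of distinct fundamental weights, possibly empty.
\end{other*}

\subsection{Homomorphisms}
\label{ss:Transfer}
Let $H$ be a connected reductive group whose root system is simply-laced.
The dominant cocharacters of $H$ index the irreducible representations of
the Langlands dual group $H^\vee$. A homomorphism from $H$ to $G$ does not
in general induce a homomorphism between the dual groups, but it does carry
bundles to bundles.

\begin{proposition}
\label{pr:Transfer}
Let $\psi:H\to G$ be a homomorphism, let $\eta_1,\ldots,\eta_n$ be dominant
cocharacters of $H$, and let $\lambda_j$ be the dominant cocharacter of $T$
conjugate to $\psi\circ\eta_j$. If the tensor product of the
representations of $H^\vee$ with highest weights $\eta_j$ has a non-zero
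invariant, then so has $V(\bl)$.
\end{proposition}
\begin{proof}
The definition of our bundles makes sense for $H$ and the $\eta_j$. Take
the points and the elements of $H$ in general position. By
Theorem~\ref{th:Criterion} and Lemma~\ref{le:Generic}, applied to each
simple factor of the adjoint group of $H$, the type of the resulting
$H$-bundle is a central cocharacter. This type is congruent to
$\sum_j\eta_j$ modulo the coroot lattice of $H$, and $\sum_j\eta_j$ belongs
to that lattice, since there is an invariant. So the type is zero and the
$H$-bundle is trivial. The $G$-bundle it induces through $\psi$ is of the
form $\cE(\bl,\bp,\bg)$, and Theorem~\ref{th:Criterion} applies.
\end{proof}

\begin{other*}{Remark}
The assumption that $G$ is simply-laced is needed here. For the inclusion
of a long root subgroup $SL_2$ in $Sp_4$, the adjoint representation of
$PGL_2$ corresponds to the vector representation of $SO_5$. The cube of the
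former has an invariant, and the cube of the latter has none. We do not
know whether a smallest component always exists in the types that are not
simply-laced.
\end{other*}

\end{document}
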